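\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\Hst}{\mathcal H^{\mathrm{st}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{On a Satake compactification for strata of abelian differentials}
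\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cH(\mu)$ be a stratum of holomorphic abelian differentials. We prove that the homogeneous holomorphic functions on $\cH(\mu)$ whose growth is controlled by the shortest saddle connection form a finitely generated ring. Its $\Proj$ is a normal projective compactification of $\PP\cH(\mu)$, in which every degeneration other than the pinching of one cylinder occurs in codimension at least two. In particular, any finite subset of a component of $\PP\cH(\mu)$ lies on a complete curve along which the zeros never collide and the singular fibres are irreducible with one node. The main tool is a canonical way of cutting off the large part of a degenerating flat surface.
\end{abstract}

\section{Motivation and statement of the results}

Let $\mu=(m_1,\dots,m_n)$, $n\geq1$, be non-negative integers with sum $2g-2$. The stratum $\cH(\mu)$ parametrizes smooth pointed curves $(X,p_1,\dots,p_n)$ of genus $g$ with a holomorphic form $\omega$ of divisor $\sum m_jp_j$. It is an orbifold of dimension $N=2g+n-1$, and we set $\PP\cH(\mu)=\cH(\mu)/\C^*$. Write $\sys(X,\omega)$ for the length of a shortest saddle connection of the flat metric $|\omega|$. By a {\em modular form of weight $k\geq 0$} we mean a holomorphic function $F$ on $\cH(\mu)$ such that
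\begin{equation}\label{eq:modular}
F(X,\lambda\omega)=\lambda^{-k}F(X,\omega)\quad(\lambda\in\C^*),\qquad \sys^k|F|\ \text{ is bounded}.
\end{equation}
Modular forms make up a graded ring $R(\mu)$. For $\mu=(0)$ it is the ring of modular forms for $SL_2(\mathbb Z)$.

The mildest way to leave the stratum is to make some cylinders infinitely long. The limits are stable pointed curves with a generator $\omega$ of $\omega_X(-\sum m_jp_j)$. Adding them, we get a partial compactification $\Hst(\mu)$ of $\cH(\mu)$.

For the moduli space $\cM_g$, $g\geq3$, modular forms have three well-known consequences (see \cite{BB,HM}).
\begin{enumerate}
\item[(M1)] They define a projective compactification, the Satake compactification, whose boundary has codimension two.
\item[(M2)] Every finite subset of $\cM_g$ lies on a complete curve.
\item[(M3)] Holomorphic sections of powers of the Hodge line bundle are algebraic (Koecher's principle).
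\end{enumerate}
Here is what is known in this direction for strata; see \cite{CY26} for a survey.
\begin{enumerate}
\item[(S1)] (Bainbridge, Chen, Gendron, Grushevsky and M\"oller \cite{MS}) The space of multi-scale differentials compactifies $\PP\cH(\mu)$, and it is projective by \cite{CCM}. The complement of $\PP\Hst(\mu)$ in it is a union of divisors, called {\em vertical}.
\item[(S2)] (Mirzakhani and Wright \cite{MW}) One gets a smaller space by keeping only the largest part of a degenerating surface. Chen and Wright \cite{CW} proved that this space is in general not an algebraic variety.
\item[(S3)] Hyperelliptic components and some strata of low genus are related to deformations of quasi-homogeneous singularities. This compactifies them inside weighted projective spaces \cite{Pin,LM,CY25}.
\item[(S4)] Teichm\"uller curves close up to complete curves in $\PP\Hst(\mu)$ (see \cite{CM}), but there are only countably many of them. Gheorghita \cite{Ghe} and Chen \cite{Che22} used them to prove that merging two zeros gives an extremal divisor.
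\item[(S5)] (Gendron \cite{Gen}) There is no complete curve in $\cH(\mu)$. Chen \cite{Che19} asked whether $\PP\cH(\mu)$ can contain one. Mullane \cite{Mul} has excluded this when $\sum m_j(m_j+2)/(m_j+1)\leq12$.
\end{enumerate}
Some projectivized strata are affine \cite{Che22}, so we cannot hope to contract the whole boundary in general. In view of (S4), the natural analogue of (M1) and (M2) is the following.

\begin{que}\label{que}
Does $\PP\Hst(\mu)$ have a projective compactification with boundary of codimension at least two? Does it contain a complete curve through a general point?
\end{que}

To our knowledge this was open outside the special cases coming from (S3). We answer it for all strata, by doing the opposite of (S2) and keeping only the smallest part of the surface.

An {\em arc} is a holomorphic family $(X_t,\omega_t)$, $0<|t|\ll1$, in the stratum, such that the curves extend to a stable family over the disk and $\omega_t$ is meromorphic in $t$. For each irreducible component $C$ of $X_0$ there is a unique integer $e_C$ such that $t^{-e_C}\omega_t$ has a non-zero limit on $C$. Put $e=\max e_C$, and let $Y$ be the union of the components with $e_C=e$. We mark on $Y$ the points $p_j$ that it contains and the points where it meets the rest of $X_0$. The pair $(Y,\eta)$, with $\eta=\lim t^{-e}\omega_t$, is the {\em small limit} of the arc.

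\begin{thm}\label{thm:main}
Let $\cH(\mu)$ be a stratum of holomorphic differentials.
\begin{enumerate}
\item[(i)] The ring $R(\mu)$ is finitely generated and consists of regular functions. The projective variety $\PP\cH^*(\mu)=\Proj R(\mu)$ is normal and contains $\PP\Hst(\mu)$ as a dense open subset.
\item[(ii)] There is a finite morphism $\phi\colon\PP\cH^*(\mu)\to\PP^r$ under which the limits of two arcs have the same image if and only if their small limits are isomorphic, up to a scalar and a renumbering of the marked points.
\item[(iii)] The complement of $\PP\Hst(\mu)$ in $\PP\cH^*(\mu)$ has codimension at least two.
\end{enumerate}
\end{thm}

\begin{rmk}
By (ii), small limits are the points of a projective variety, in contrast with (S2). The bound in (iii) is sharp (Example \ref{ex:hyp}). The theorem does not decide Chen's question in (S5). It shows that a curve can avoid all degenerations except the pinching of a single cylinder, and we do not know whether that one can ever be avoided too.
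\end{rmk}

We now describe the proof. Modular forms are sections of powers of a nef and big line bundle, which we must show to be semiample. In positive characteristic, Keel \cite{Kee} reduces such a problem to the locus where the bundle is not big. Over $\C$ one also needs its infinitesimal neighbourhoods (compare \cite{Bir}), and the obstruction is real: Keel shows that $\psi$ is not semiample on $\Mbar_{g,1}$ for $g\geq3$. On a stratum, the flat structure removes this obstruction. We cut off the large part of a degenerating surface and close the holes with poles, without changing the periods of the small part. Functions on the boundary thus extend canonically to all orders. Periods play a comparable role in the recent construction of Baily--Borel compactifications of period images \cite{BFMT}.

Small limits may be disconnected and have poles, so we need more general strata. A {\em signature} $\sigma$ is a non-empty finite collection of tuples of integers, the $i$-th of length $n_i$ and sum $2g_i-2$, with $g_i\geq0$ and $2g_i-2+n_i>0$. Signatures are taken up to reordering. We set $\chi(\sigma)=\sum(2g_i-2+n_i)$, and let $\cH(\sigma)\subset\Hst(\sigma)$ be the products of the spaces attached to the tuples. Marked points of order $m_j\geq0$ are called {\em marked zeros}, and saddle connections join marked zeros. Modular forms, arcs and small limits are defined as before. Modular forms extend holomorphically to $\Hst(\sigma)$ (Lemma \ref{lem:forms}).

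A form $f$ of weight $k$ is {\em symmetric} if it does not depend on the numbering of the marked points and components. It has {\em order $a$} if along every arc
$$f(X_t,t^{-e}\omega_t)=O\big(|t|^{a(e-\min e_C)}\big).$$
Let $\cS$ be the finite set of signatures $\sigma$ with $\chi(\sigma)\leq\chi(\mu)$ whose non-negative entries all occur in $\mu$. The following result plays the role of the surjectivity of Siegel's $\Phi$-operator.

\begin{thm}\label{thm:ext}
For every $\tau\in\cS$ there are integers $a,k_0$ with the following property. If $f$ is a symmetric modular form on $\cH(\tau)$ of weight $k\geq k_0$ and order $a$, then there are symmetric modular forms $F_\sigma$ of weight $k$ on $\cH(\sigma)$, $\sigma\in\cS$, such that
\begin{enumerate}
\item[(a)] $F_\tau=f$, and $F_\sigma=0$ for all other $\sigma$ with $\chi(\sigma)\leq\chi(\tau)$;
\item[(b)] $F_\mu(X_t,t^{-e}\omega_t)\to F_\sigma(Y,\eta)$ along every arc in $\cH(\mu)$ with small limit $(Y,\eta)\in\Hst(\sigma)$.
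\end{enumerate}
\end{thm}

Theorem \ref{thm:main} gives the following analogues of (M2) and (M3).

\begin{cor}\label{cor:curves}
Every finite subset of a connected component of $\PP\cH(\mu)$ lies on an irreducible complete curve in $\PP\Hst(\mu)$ whose singular members are irreducible with one node.
\end{cor}

\begin{cor}\label{cor:koecher}
Every holomorphic function on $\Hst(\mu)$ that is homogeneous of degree $-k\leq0$ is a modular form. Every meromorphic function on $\PP\Hst(\mu)$ is rational.
\end{cor}

\medskip
\textbf{Basic assumptions and notation:} We work over $\C$, and varieties may be disconnected. In the statements above, projectivized strata are coarse moduli spaces. We use two standard facts. First, $\Hst(\sigma)$ is a smooth algebraic moduli stack in which the nodes can be smoothed independently: it is a product of loci of multi-scale differentials with one level \cite{MS}. Second, periods identify $\cH(\sigma)$ locally with an open subset of $H^1(X\setminus\{\text{poles}\},\{\text{marked zeros}\};\C)$ (see \cite{kdiff}).

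\section{Some results on degenerations of differentials}

\subsection{Scales and levels}

This subsection recalls a part of the theory of multi-scale differentials \cite{MS}, from a point of view close to \cite{CGHMS}. We include the short proofs.

A {\em family of signature $\sigma$} over a germ $(W,0)$ of normal complex space consists of a family $\cX\to W$ of stable pointed curves, of the type given by $\sigma$, and a meromorphic section $\omega$ of $\cK=\omega_{\cX/W}(-\sum m_jp_j)$. We require that, over the complement $W^\circ$ of a proper analytic subset, the fibres be smooth and $\omega$ generate $\cK$. The total space $\cX$ is then normal.

\begin{lem}\label{lem:scales}
For every irreducible component $C$ of $X_0$ there is a meromorphic function $s_C$ on $W$, unique up to a unit, such that $\omega/s_C$ generates $\cK$ at the points of $C$ that are smooth on $X_0$.

If $uv=f$ is a local equation of a node, with $v$ a coordinate on $C$ and $u$ a coordinate on $C'$, then
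\begin{equation}\label{eq:node}
\omega=s_C\,h\,v^{-\kappa}\frac{dv}{v}
\end{equation}
for an integer $\kappa$ and a unit $h$. Moreover $s_C/(s_{C'}f^\kappa)$ is a unit.
\end{lem}
\begin{proof}
Near a smooth point of $X_0$, the space $\cX$ is the product of $W$ and a disk, and $\omega$ is given by a meromorphic function $\varphi(w,z)$ without zeros or poles over $W^\circ$. Over a general point of a divisor $\{t=0\}$ of $W$, the function $\varphi$ is a power of $t$ times a unit. So $\varphi(w,z)/\varphi(w,0)$ is a unit in codimension one, hence a unit. Take $s_C=\varphi(w,0)$. Since the smooth points of $X_0$ on $C$ form a connected set, the same $s_C$ works at all of them.

At a node, define $h$ by (\ref{eq:node}), choosing $\kappa$ so that $h$ has winding number zero on the annuli $\{uv=f(w),\ |u|,|v|\leq\rho\}$, $w\in W^\circ$. Then $\log|h|$ is harmonic on each annulus and has the same mean on both boundary circles. It is uniformly bounded on $|v|=\rho$. On $|u|=\rho$ it differs from $\log|s_{C'}f^\kappa/s_C|$ by a uniformly bounded function. Therefore $\log|s_{C'}f^\kappa/s_C|$ is bounded, and so is $\log|h|$ by the maximum principle. We conclude by normality.
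\end{proof}

We call $s_C$ the {\em scale} of $C$.

\begin{df}
A family is a {\em degeneration} if, for any two components $C,C'$ of $X_0$, one of $s_C/s_{C'}$ and $s_{C'}/s_C$ is holomorphic.
\end{df}

Arcs are the degenerations over a disk. In a degeneration, the distinct scales (up to units) can be listed as $s_0,\dots,s_p$ in such a way that
$$\eps_i=s_i/s_{i-1}\qquad(1\leq i\leq p)$$
is holomorphic and vanishes at $0$. The components with scale $s_i$ form the $i$-th {\em level}. Level $0$ is the {\em top} and level $p$ is the {\em bottom}, and we write $s=s_p$. At a nearby point $w$ the family is again a degeneration, whose ratios of consecutive scales are, up to units, the $\eps_i$ that vanish at $w$.

By Lemma \ref{lem:scales}, a node inside one level has $\kappa=0$. At a node joining a component $C'$ to a lower component $C$ we have $\kappa\geq1$. There the limit of $\omega/s_C$ has a pole of order $\kappa+1$ on $C$, and the limit of $\omega/s_{C'}$ is holomorphic on $C'$. If $p=0$, then $\omega/s$ generates $\cK$ everywhere and defines a map $W\to\Hst(\sigma)$.

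\begin{lem}\label{lem:sys}
In a degeneration, every bottom component contains a marked zero. Moreover $\sys(X_w,\omega_w)/|s(w)|$ lies between two positive constants for $w\in W^\circ$ near $0$.
\end{lem}
\begin{proof}
Let $C$ be the normalization of a bottom component, of genus $g_C$ and with $n_C$ special points. The limit of $\omega/s$ has poles at all preimages of nodes. If $C$ had no marked zero, we would get $2g_C-2\leq-n_C$, against stability.

Stability also gives $H_1(C\setminus\{\text{poles}\},\{\text{marked zeros}\})\neq0$. The flat metric is complete, so $C$ carries a saddle connection. It persists on nearby fibres, which gives the upper bound. On the other hand, a marked zero on any component $C'$ is the centre of a standard conical disk in $X_w$, free of other marked points, whose radius is at least a constant times $|s_{C'}(w)|$. Since $s/s_{C'}$ is bounded, the lower bound follows.
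\end{proof}

\subsection{Truncations}

The existence statement in the next lemma is the normal form of \cite[Section 4]{MS}. What we need most is the uniqueness statement.

\begin{lem}\label{lem:normal}
Suppose that $\kappa\geq1$ in (\ref{eq:node}). After multiplying $v$ by a unit and $u$ by its inverse, we have
\begin{equation}\label{eq:normal}
\omega=s_C\,(v^{-\kappa}+r)\frac{dv}{v},\qquad r\in\cO_{W,0}.
\end{equation}
If $v'$ is another coordinate with this property, for any choice of the scale $s_C$, then $v'=v\cdot b(v,w)$, where $b$ is a unit that depends only on $v$ and $w\in W$.
\end{lem}
\begin{proof}
Write $h=\sum_{i\geq0}a_iv^i+\sum_{i\geq1}b_iu^i$ with $a_i,b_i\in\cO_{W,0}$, and put
$$r=a_\kappa,\qquad \tilde h=\sum_{i\geq0,\ i\neq\kappa}\frac{\kappa}{\kappa-i}\,a_iv^i+\sum_{i\geq1}\frac{\kappa}{\kappa+i}\,b_iu^i .$$
Then $\tilde h$ is a unit and $\omega/s_C=-\frac1\kappa d(v^{-\kappa}\tilde h)+r\,dv/v$. So the coordinate $ve^{-\theta}$ satisfies (\ref{eq:normal}) as soon as
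$$e^{\kappa\theta}+\kappa rv^\kappa\theta=\tilde h.$$
The implicit function theorem provides a solution $\theta$ near the node, where $v=0$.

Now let $v$ and $v'$ both satisfy (\ref{eq:normal}). The ideal $(v)$ does not depend on the presentation of the node, so $v'=ve^{-\theta}$ with $\theta$ holomorphic near the node. Multiplying $v'$ by a unit of $\cO_{W,0}$, we may assume that the two scales agree. Integration around the annuli shows that the two functions $r$ agree too. Hence
$$\gamma=v^{-\kappa}(e^{\kappa\theta}-1)+\kappa r\theta$$
is constant on the smooth fibres. It is holomorphic where $v\neq0$, so $\gamma\in\cO_{W,0}$. Thus $\theta$ solves the equation $e^{\kappa\theta}+\kappa rv^\kappa\theta=1+\gamma v^\kappa$, which does not involve $u$. By uniqueness in the implicit function theorem, $\theta$ is a function of $(v,w)$.
\end{proof}

Fix a degeneration and $1\leq i\leq p$. Keep the part of $\cX$ around the levels $i,\dots,p$. At each node joining these levels to a higher one, choose $v$ as in (\ref{eq:normal}), cut along $|v|=\rho$, and glue in the disks $\{|v|\leq\rho\}\times W$. Mark the point $v=0$ and extend $\omega$ by formula (\ref{eq:normal}). The result is a degeneration over $W$, which we call the {\em $i$-th truncation} and denote by $\omega^{(i)}$.

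By Lemma \ref{lem:normal}, a change of the coordinate $v$ extends over the new disks. So $\omega^{(i)}$ is well defined up to isomorphism, and it has the following properties.
\begin{enumerate}
\item[(T1)] It commutes with rescaling $\omega$. It commutes with base change along any map of germs $(W',0)\to(W,w)$ whose image meets $W^\circ$, where $w$ is $0$ or any nearby point with $\eps_i(w)=0$.
\item[(T2)] Its scales are $s_i,\dots,s_p$, and its own truncations are $\omega^{(i+1)},\dots,\omega^{(p)}$.
\item[(T3)] Its signature $\sigma'$ satisfies $\chi(\sigma')<\chi(\sigma)$. If $\sigma\in\cS$, then $\sigma'\in\cS$.
\end{enumerate}
For (T3), note that $\chi$ is the sum of the positive numbers $\chi_C=2g_C-2+n_C$ over the components of the central fibre, and that the new marked points are poles. We also put $\omega^{(0)}=\omega$. The degeneration $\omega^{(p)}/s$ has one level, and its central fibre is the small limit of any arc through $0$, up to a scalar.

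\subsection{A projective model}

We use the following property of the cotangent classes (see \cite[Section 4]{Kee}; it also follows from the curvature formula of \cite{Wol}):
\begin{equation}\label{eq:psi}
\text{$\psi_j$ is nef on $\Mbar_{g,n}$, and big on every subvariety that meets $\cM_{g,n}$.}
\end{equation}

\begin{pro}\label{pro:model}
For every signature $\sigma$ there are a normal projective variety $P=P_\sigma$ carrying a family of stable curves, a line bundle $L$ and an effective Cartier divisor $E$, all acted on by a finite group $G$, with the following properties.
\begin{enumerate}
\item[(a)] There is a finite surjective map $P\setminus E\to\PP\Hst(\sigma)$, which identifies the coarse space with $(P\setminus E)/G$. The preimage $P^\circ$ of $\PP\cH(\sigma)$ is dense in $P$ and is a $G$-torsor over $\PP\cH(\sigma)$. On $P\setminus E$, the bundle $L$ is the tautological bundle, with fibre $\C\omega$.
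\item[(b)] At every point of $P$, a generator $\omega$ of $L$ defines a degeneration with $s=1$, and $E$ has local equation $\eps_1\cdots\eps_p$.
\item[(c)] $L$ is nef, and it is big on every subvariety not contained in $E$.
\end{enumerate}
\end{pro}
\begin{proof}
Put $\cM=\prod\cM_{g_i,n_i}$. There is an \'etale Galois cover of $\cM$, with group $G$, such that the normalization $T$ of $\Mbar$ in it is a projective variety \cite{BP}. Let $U$ be the normalization of $T\times_{\Mbar}\PP\Hst(\sigma)$. It has the properties required of $P\setminus E$ in (a).

The leading coefficient of $\omega$ at a marked zero $p_j$ is a non-zero element $c_j$ of the line $\psi_j^{m_j+1}$. Let $\PP(\mathcal V)\to T$ be the bundle of lines in $\mathcal V=\bigoplus\psi_j^{-(m_j+1)}$, the sum being taken over the marked zeros. The vector $(c_j^{-1})_j$ defines a map $U\to\PP(\mathcal V)$, under which $\cO(1)$ pulls back to the tautological bundle. This map is quasi-finite, because each connected component of the curve has a marked zero. By Zariski's main theorem, $U$ is a dense open subset of the normalization $Q$ of $\PP(\mathcal V)$ in $U$, which is finite over $\PP(\mathcal V)$.

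A local generator of $\cO(1)$ on $Q$ defines a family of signature $\sigma$. Consider the fractional ideals
$$\prod_{C,C'}(s_C,s_{C'})^{\chi_C\chi_{C'}}.$$
When components merge at a nearby point, their scales agree up to units and the numbers $\chi_C$ add up. So these ideals glue to a coherent sheaf on $Q$, trivial on $U$. Let $P$ be its normalized blow-up and $L$ the pull-back of $\cO(1)$. On $P$ each ideal $(s_C,s_{C'})$ is principal, hence generated by one of the two scales. So a generator of $L$ defines a degeneration.

For such a generator, the $c_j^{-1}$ are holomorphic and have no common zero. Moreover $c_j$ is the scale of the component containing $p_j$, up to a unit. Since the bottom level contains a marked zero, $s$ is a unit. The functions $\eps_1\cdots\eps_p=s/s_0$ define a divisor $E$ disjoint from $U$. Over $P\setminus E$ there is only one level, so we get a map $P\setminus E\to U$ that is the identity on $U$. Hence $P\setminus E=U$. This proves (a) and (b).

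The bundle $L$ is a quotient of $\bigoplus\psi_j^{m_j+1}$, so it is nef. Let $V\not\subset E$ be a subvariety and $V_0\subset T$ its image. Every irreducible component of the general curve over $V_0$ contains a marked zero, by Lemma \ref{lem:sys}. A finite cover of $V_0$ maps finitely to $\prod_C\Mbar_{g_C,n_C}$, and its image in each factor meets the interior. By (\ref{eq:psi}), the class $\Psi=\sum(m_j+1)\psi_j$ is big on $V_0$. Since $\cO(1)$ is relatively ample and $V\to\PP(\mathcal V)$ is generically finite onto its image, $L+m\Psi$ is big on $V$ for $m\gg0$. Finally, $c_j^{-1}$ is a non-zero section of $L-(m_j+1)\psi_j$ on $V$. So a multiple of $L$ is the sum of $L+m\Psi$ and an effective divisor on $V$, which proves (c).
\end{proof}

\begin{lem}\label{lem:lift}
Let $(P,L,E)$ be as in Proposition \ref{pro:model}, and let $a\geq1$.
\begin{enumerate}
\item[(a)] There are $b\geq a$ and $k_0$ such that, for $k\geq k_0$, every section of $L^k|_{bE}$ agrees on $aE$ with a global section of $L^k$.
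\item[(b)] Given a finite subset of $P\setminus E$, there are arbitrarily large $k$ for which sections of $L^k(-aE)$ take any prescribed values on it.
\end{enumerate}
\end{lem}
\begin{proof}
The augmented base locus of a nef line bundle is the union of the subvarieties on which it is not big (Nakamaye's theorem; see \cite{Bir} for singular varieties). For $L$, it is therefore contained in $E$. Choose $A$ ample with $A-E$ ample, and $m>0$ such that the base ideal $\mathfrak b$ of $|mL-A|$ is trivial off $E$. For $q\gg0$, products of sections of $q(mL-A)$ and of $q(A-E)$ prove (b).

Let $\pi\colon P'\to P$ be the blow-up of $\mathfrak b$, with exceptional divisor $D$. Then $H=\pi^*(mL-E)-D$ is ample. Fix $q\geq a$ so large that $\pi_*\cO(-qD)=\mathfrak b^q$ and that $H^1(P',qH+M)=0$ for every nef $M$. This is possible by Fujita's vanishing theorem \cite[Theorem 1.4.35 and Lemma 5.4.24]{Laz}. Put $J=\mathfrak b^q(-qE)$. The Leray spectral sequence gives $H^1(P,L^k\otimes J)=0$ for all $k\geq qm$, so every section of $L^k\otimes\cO/J$ lifts to $P$. To get (a), take $b$ with $\cO(-bE)\subseteq J\subseteq\cO(-aE)$.
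\end{proof}

\subsection{An extension theorem for modular forms}

\begin{lem}\label{lem:forms}
Let $F$ be a modular form of weight $k$ on $\cH(\sigma)$. For every degeneration, $s^kF(\omega)$ extends holomorphically from $W^\circ$ to $W$. In particular, $F$ extends to $\Hst(\sigma)$. The map $F\mapsto F(\omega)\,\omega^{\otimes k}$ identifies the space of modular forms of weight $k$ with $H^0(P_\sigma,L^k)^G$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:sys}, the function $s^kF(\omega)$ is bounded near $0$, and $W$ is normal. Conversely, an invariant section of $L^k$ gives a homogeneous holomorphic function on $\cH(\sigma)$. It satisfies (\ref{eq:modular}) by Lemma \ref{lem:sys} and the compactness of $P_\sigma$.
\end{proof}

\begin{df}
A {\em $(c,a)$-system of weight $k$} is a collection $F$ of symmetric modular forms $F_\sigma$ of weight $k$, one for each $\sigma\in\cS$ with $\chi(\sigma)\leq c$, such that
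\begin{equation}\label{eq:cong}
s^kF(\omega)\equiv s^kF(\omega^{(i)})\pmod{\eps_i^{\,a}}\qquad(1\leq i\leq p)
\end{equation}
for every degeneration with one of these signatures.
\end{df}

Here and below we omit the subscript of $F$. It is enough to check (\ref{eq:cong}) on arcs. Indeed, both sides are holomorphic and $W$ is normal, so divisibility can be tested on disks transverse to $\{\eps_i=0\}$ at its general points, and (T1) applies to these disks. On an arc, it can be checked after a finite base change.

\begin{pro}\label{pro:step}
For all $c,a\geq1$ there are $a'\geq a$ and $k_0$ such that every $(c-1,a')$-system of weight $k\geq k_0$ extends to a $(c,a)$-system.
\end{pro}
\begin{proof}
By (T3), the finitely many $\sigma\in\cS$ with $\chi(\sigma)=c$ can be treated one at a time. Fix one, put $P=P_\sigma$, take $b$ and $k_0$ from Lemma \ref{lem:lift}(a), and set $a'=cb$. Let $F$ be a $(c-1,a')$-system of weight $k\geq k_0$.

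For $x\in E$ and a generator $\omega$ of $L$ at $x$, consider the germ
$$\beta_x=F(\omega^{(1)})\,\omega^{\otimes k}.$$
By (T2) and Lemma \ref{lem:forms} it is a holomorphic germ of section of $L^k$. By homogeneity it does not depend on the choice of $\omega$.

We claim that these germs glue to a section of $L^k|_{bE}$. Let $y\in E$ be close to $x$, and let $i$ be the first index with $\eps_i(y)=0$. By (T1), $\beta_y$ is the germ at $y$ of $F(\omega^{(i)})\,\omega^{\otimes k}$. Applying (\ref{eq:cong}) to the degenerations $\omega^{(1)}$ and $\omega^{(i)}$, and using (T2), we find
\begin{equation}\label{eq:chain}
F(\omega^{(1)})\equiv F(\omega^{(j)})\equiv F(\omega^{(i)})\pmod{\eps_j^{\,a'}}\qquad(i\leq j\leq p).
\end{equation}
Put $\delta=F(\omega^{(1)})-F(\omega^{(i)})$. A stable curve of signature $\sigma$ has at most $c$ components, so $p<c$. Hence $\delta^c$ is divisible by $(\eps_i\cdots\eps_p)^{cb}$. By normality $\delta$ is divisible by $(\eps_i\cdots\eps_p)^b$, which is a local equation of $bE$ at $y$. This proves the claim.

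Lemma \ref{lem:lift}(a) now gives $\beta\in H^0(P,L^k)$ with $\beta\equiv\beta_x$ modulo $(\eps_1\cdots\eps_p)^a$ at every $x\in E$. Together with the first congruence in (\ref{eq:chain}), which holds for all $j$, this yields
\begin{equation}\label{eq:beta}
\beta\equiv F(\omega^{(j)})\,\omega^{\otimes k}\pmod{\eps_j^{\,a}}\qquad(1\leq j\leq p).
\end{equation}
Condition (\ref{eq:beta}) is preserved by $G$. So we may replace $\beta$ by its average over $G$, which is a modular form by Lemma \ref{lem:forms}.

After a finite base change and a rescaling, every arc of signature $\sigma$ is pulled back from $P$, because $P$ is proper and stable models are unique. By (T1) and (\ref{eq:beta}), our form satisfies (\ref{eq:cong}) on all arcs, hence on all degenerations. Its average over the renumberings is symmetric and still satisfies (\ref{eq:cong}). We take this average as $F_\sigma$.
\end{proof}

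\begin{proof}[Proof of Theorem \ref{thm:ext}]
Put $a_{\chi(\mu)}=1$. For $c=\chi(\mu),\dots,\chi(\tau)+1$ in turn, let $a_{c-1}$ be the integer $a'$ that Proposition \ref{pro:step} attaches to $(c,a_c)$. Let $a=a_{\chi(\tau)}$, and let $k_0$ be larger than all the bounds on the weight met along the way. None of these choices depends on $k$.

If $f$ has order $a$, the forms prescribed in (a) are a $(\chi(\tau),a)$-system, since the right-hand side of (\ref{eq:cong}) is zero by (T3). Repeated use of Proposition \ref{pro:step} extends it to a $(\chi(\mu),1)$-system. Property (b) is (\ref{eq:cong}) for $i=p$, evaluated at $t=0$. When $p=0$ it is just continuity on $\Hst(\mu)$.
\end{proof}

\section{Contracting the boundary: proof of Theorem \ref{thm:main}}

Let $(P,L,E,G)$ be the model of Proposition \ref{pro:model} for the signature $\mu$. For $x\in P$ and a generator $\omega$ of $L$ at $x$, let $(Y_x,\eta_x)$ be the central fibre of $\omega^{(p)}$. Up to a scalar, it is the small limit of every arc through $x$. Write $x\sim y$ if $(Y_x,\eta_x)$ and $(Y_y,\eta_y)$ are isomorphic up to a scalar and a renumbering.

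Let $R'\subseteq R(\mu)$ be the graded subring of the forms $F$ for which the value of $F(\omega)$ at $x$ depends only on the isomorphism class of $(Y_x,\eta_x)$, up to renumbering. It contains the forms $F_\mu$ of Theorem \ref{thm:ext}.

\subsection{Proof of statements (i) and (ii)}

Let $x\in P$, with $(Y_x,\eta_x)\in\Hst(\tau)$. We claim that some $F\in R'$ of positive weight does not vanish at $x$. Moreover, given $y\not\sim x$ with $(Y_y,\eta_y)\in\Hst(\tau')$ and $\chi(\tau')\leq\chi(\tau)$, we can ask that $F$ vanish at $y$.

Take $a,k_0$ from Theorem \ref{thm:ext} for $\tau$. Only finitely many points of $P_\tau\setminus E_\tau$ lie over $(Y_x,\C\eta_x)$ and its renumberings. By Lemma \ref{lem:lift}(b), for some $k\geq k_0$ there is a section of $L^k(-aE_\tau)$ that is non-zero at all of them. If $\tau'=\tau$, we also make it vanish at the points over $(Y_y,\C\eta_y)$. Multiply its conjugates under the group of $P_\tau$, and then the renumberings of the resulting form. We obtain a symmetric modular form $f$ of order $a$, which is non-zero at $(Y_x,\eta_x)$, and zero at $(Y_y,\eta_y)$ if $\tau'=\tau$. The form $F_\mu$ of Theorem \ref{thm:ext} proves the claim, because $F_{\tau'}=0$ when $\tau'\neq\tau$.

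It follows that finitely many elements $F_0,\dots,F_r\in R'$ of the same weight have no common zero. They define a $G$-invariant morphism $\phi\colon P\to\PP^r$, and $x\sim y$ implies $\phi(x)=\phi(y)$. By noetherianity we may choose them so that the closed set $\{\phi(x)=\phi(y)\}\subseteq P\times P$ is minimal. Suppose that this set contains a pair with $x\not\sim y$. Passing to all monomials of a suitable degree in the $F_i$, and adding a power of the form given by the claim, we would make the set smaller. Therefore
\begin{equation}\label{eq:fibres}
\phi(x)=\phi(y)\iff x\sim y.
\end{equation}

In particular $L$ is semiample. Its ring of sections is thus finitely generated, and so is the ring of $G$-invariants, which is $R(\mu)$ by Lemma \ref{lem:forms}. Modular forms are regular by GAGA. Let
$$\Phi\colon P\longrightarrow P^*=\Proj\bigoplus_kH^0(P,L^k)$$
be the associated morphism. It is the Stein factorization of $\phi$, and $\PP\cH^*(\mu)=P^*/G$ is normal. By Proposition \ref{pro:model}(c), $\Phi$ contracts no curve that meets $P\setminus E$. As its fibres are connected, each point of $P\setminus E$ is a whole fibre. So $\Phi$ is an open immersion on $P\setminus E$, and the complement of the image is $\Phi(E)$. Dividing by $G$ gives (i). Finally, $\phi$ induces a finite morphism on $P^*/G$, and (ii) is (\ref{eq:fibres}). \qed

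\subsection{Proof of statement (iii)}

Since $\dim\PP\cH(\mu)=N-1$, we must show that $\dim\phi(D)\leq N-3$ for every irreducible component $D$ of $E$. Let $W$ be a small smooth neighbourhood of a general point of $D$. Then $\eps_1$ vanishes on $D\cap W$. The map
$$\phi^-=\big[F_0(\omega^{(1)}):\dots:F_r(\omega^{(1)})\big]\colon W\longrightarrow\PP^r$$
is what we compare with $\phi$. To give it a meaning, we take $F_0,\dots,F_r$ to be members of $(\chi(\mu),1)$-systems. This is allowed: the forms produced by Theorem \ref{thm:ext} are of this kind, products of such systems are again systems, and $\dim\phi(D)=\dim\Phi(D)$ for any choice of forms without common zeros. By (\ref{eq:cong}), the map $\phi^-$ is holomorphic near $D\cap W$ and agrees with $\phi$ on it. By semicontinuity, it suffices to prove that $\phi^-$ has rank at most $N-3$ on $W^\circ$.

Let $X$ be a fibre over $W^\circ$ and $Z$ its set of marked points. The circles used in the first truncation cut $X$ into a top part $X^+$ and a lower part $X^-$. The truncated curve minus its poles retracts onto $X^-$, and $\omega^{(1)}=\omega$ there. So the period vector of $\omega^{(1)}$ lies in the image of the restriction map
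\begin{equation}\label{eq:restr}
H^1(X,Z;\C)\longrightarrow H^1(X^-,Z\cap X^-;\C).
\end{equation}
This image is locally constant on $W^\circ$.

Since $\mu$ has no poles, the limit of $\omega/s_0$ is a non-zero section of the dualizing sheaf of the top level. Hence $X^+$ has a component of positive genus. Choose closed curves $\alpha_1,\alpha_2\subset X^+\setminus Z$ with intersection number one. Intersecting with them gives two independent classes in $H^1(X,Z;\C)$, both killed by (\ref{eq:restr}). The image of (\ref{eq:restr}) therefore has dimension at most $N-2$. Periods are local coordinates, and $\phi^-$ depends only on $\omega^{(1)}$ up to a scalar. So its rank is at most $N-3$. \qed

\subsection{Proof of the corollaries}

Curves with at least two nodes have codimension two in $\PP\Hst(\mu)$. By (iii), the locus of differentials in $\PP\Hst(\mu)$ with at most one node has a complement of codimension at least two in $\PP\cH^*(\mu)$. A general complete intersection curve of high degree through the given points is irreducible and misses this complement. A curve in $\Hst(\mu)$ with one node is irreducible, because the residue at the node is not zero. This proves Corollary \ref{cor:curves}.

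Let $F$ be as in Corollary \ref{cor:koecher}. For $d$ sufficiently divisible, $F^d$ is a section over $\PP\Hst(\mu)$ of a line bundle on $\PP\cH^*(\mu)$ whose pull-back to $P$ is $L^{kd}$. It extends by normality and (iii). By Lemma \ref{lem:forms}, $F^d$ is a modular form, and hence so is $F$. Meromorphic functions extend to $\PP\cH^*(\mu)$ by Levi's theorem, so they are rational. \qed

\begin{rmk}
On the space of multi-scale differentials, let $\xi$ be the tautological class and $D_\Gamma$ the vertical divisors. The ratio of the two scales along $D_\Gamma$ vanishes to order $\ell_\Gamma$, in the notation of \cite{CMZ}. By Lemma \ref{lem:forms}, modular forms are sections of multiples of $\xi+\sum_\Gamma\ell_\Gamma D_\Gamma$. Testing on arcs shows that they have no common zero. So this class is semiample, and it defines a morphism onto $\PP\cH^*(\mu)$ that contracts every vertical divisor.
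\end{rmk}

\section{Examples}

We close with three examples. The first recovers a classical compactification and shows that (iii) is sharp. The other two relate the theorem to (S4) and to Keel's example.

\begin{ex}[cf. \cite{Pin,LM}]\label{ex:hyp}
The hyperelliptic component of $\cH(2g-2)$ consists of the curves
$$y^2=x^{2g+1}+a_2x^{2g-1}+\dots+a_{2g+1},\qquad\omega=dx/y.$$
Replacing each $a_i$ by $t^{2i}a_i$ multiplies $\omega$ by $t^{1-2g}$. The curves with at most one node fill $\C^{2g}$ up to codimension two. By Corollary \ref{cor:koecher}, the modular forms of weight $k$ on this component are the polynomials of degree $(2g-1)k$, where $\deg a_i=2i$. The compactification is the weighted projective space $\PP(2,3,\dots,2g+1)$. For $g=1$ we find $\C[g_2,g_3]$. For $g\geq2$, the cuspidal curves form a locus of codimension two. It lies outside $\PP\Hst(2g-2)$, because the stable limits have a separating node.
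\end{ex}

\begin{ex}[cf. \cite{Ghe,Che22}]
When two zeros of orders $m_1,m_2$ collide on a smooth curve, the small limit is the form $z^{m_1}(z-1)^{m_2}dz$ on $\PP^1$. It has no moduli. By (ii), each irreducible divisor obtained by merging two zeros is contracted to a point of $\PP\cH^*(\mu)$.
\end{ex}

\begin{ex}[cf. \cite{Kee}]
For $\mu=(2g-2)$ there is one marked zero, and the proof of Proposition \ref{pro:model} gives $L=(2g-1)\psi$. Hence $\psi$ is semiample on the normalization of the closure of $\PP\cH(2g-2)$ in $\Mbar_{g,1}$, although it is not semiample on $\Mbar_{g,1}$ itself for $g\geq3$.
\end{ex}

\end{document}
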